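# Density of homoclinic orbits for generic convex billiards and area-preserving maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhang proved that, for a generic convex billiard on a convex sphere, every hyperbolic periodic orbit has a transverse homoclinic orbit. We prove that, $C^r$-generically for $2\le r\le\infty$, the reflection points of these homoclinic orbits are dense among the reflection points of all orbits asymptotic to the periodic orbit. The proof rests on a $C^\infty$ connecting lemma for non-negative Hamiltonian perturbations. The same lemma shows that, for a $C^r$-generic area-preserving diffeomorphism of a closed oriented surface, $1\le r\le\infty$, the transverse homoclinic points of every hyperbolic periodic point are dense in the union of its invariant manifolds.

## 1. Introduction

Let $p$ be a hyperbolic periodic point of a surface diffeomorphism, with invariant manifolds $W^s(p)$ and $W^u(p)$. Put
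$$W(p)=W^s(p)\cup W^u(p),\qquad K(p)=\overline{W(p)}.$$
A *homoclinic point* of $p$ is a point of $W^s(p)\cap W^u(p)\setminus\{p\}$, and its orbit is a *homoclinic orbit*. Let $\mathcal H(p)$ be the closure of the set of transverse homoclinic points of $p$. Poincaré's connecting problem, as stated in [Z, §1], asks whether the following hold generically for every $p$.

- **(P1)** The point $p$ has a homoclinic point.
- **(P2)** The set $W^s(p)\cap W^u(p)$ is dense in $W(p)$.

We consider billiards on $S^2$ with a fixed smooth metric of positive curvature, or in the Euclidean plane. Let $\mathbb T=\mathbb R/\mathbb Z$. Let $\Upsilon^r$ be the open set of $C^r$ embeddings $\gamma$ of $\mathbb T$ that have positive geodesic curvature and bound a convex disc $Q$ without conjugate points. Thus any two points of $Q$ are joined by a unique minimizing geodesic, which lies in $Q$ and along which they are not conjugate. We write $\pi$ for the projection from the billiard phase space to the boundary $\mathbb T$.

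### Previous results

For billiards, (P1) with transversality was proved by Xia and Zhang [XZ] in the plane and by Zhang [Z, Theorem 3] on convex spheres. Baldomá, Florio, Leguil and Seara [BFLS] proved that, for generic analytic planar tables, all homoclinic intersections of the length-maximizing periodic orbits are transverse. Bessa et al. [Be] obtained horseshoes for $C^2$-generic convex bodies in higher dimension. These results concern the existence and transversality of homoclinic orbits, and do not give density.

For area-preserving diffeomorphisms, (P2) is known in the $C^1$ topology, by Takens [Ta]; Xia [X1] extended this to higher dimension. In the $C^r$ topology, (P1) was proved by Pixton [Pi] on the sphere, by Oliveira [Ol] on the torus, and by Le Calvez and Sambarino [LS] on all closed oriented surfaces. Generic density of periodic points was proved in [AI, CPZ, EH]. For $r\ge2$, Zhang describes (P2) as "completely open even on surfaces"; see also [Fr, §6] and [X2, §10]. To my knowledge it has remained open.

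### New results

**Theorem A.** *Let $2\le r\le\infty$. For every table in a residual subset of $\Upsilon^r$ and every hyperbolic periodic point $p$, each open arc of the boundary that meets $\pi(W(p))$ contains a reflection point of a transverse homoclinic orbit of $p$.*

This strengthens the main theorems of [Z] and [XZ]. For a hyperbolic periodic orbit $O$, it says that the homoclinic class $\bigcup_{p\in O}\mathcal H(p)$ projects densely into $\bigcup_{p\in O}\pi(W(p))$. The latter set is the whole boundary or a finite union of non-degenerate arcs.

For example, suppose $O$ is the only length-maximizing periodic orbit with its rotation number. In the universal cover, consecutive points of $O$ are then joined by heteroclinic orbits [Ba, §5], so the sets $\pi(W(p))$ cover $\mathbb T$. Hence the transverse homoclinic orbits of this one periodic orbit hit a dense subset of the boundary.

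When perturbations can be localized in phase space, we obtain (P2) itself.

**Theorem B.** *Let $(M,\omega)$ be a closed connected surface with an area form, and let $1\le r\le\infty$. For every $f$ in a residual subset of $\mathrm{Diff}^r_\omega(M)$ and every hyperbolic periodic point $p$ of $f$,*
$$\mathcal H(p)=\overline{W^s(p)}=\overline{W^u(p)}.$$

Density in Theorem B refers to the topology of $M$. We do not prove the finer statement in [X2, Conjecture 2] that every segment of $W^u(p)$ contains a homoclinic point. For billiards, we prove density on the boundary of the table, and do not prove it in phase space.

### Method and credits

Suppose that a non-negative perturbation, active at the frontier of a component $U$ of $M\setminus K(p)$, creates no homoclinic orbit through its support. We surround $U$ by a curve following $W^u(p)$ and by a curve following $W^s(p)$. Because the total area is finite, these curves can be chosen close in a spectral sense, and they remain close during the perturbation. But the perturbation raises the action of the first by a definite amount and does not raise that of the second. This is a contradiction.

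Playing a positive perturbation against a spectral invariant is Irie's idea [Ir, AI]. The monotonicity in Lemma 1(a) is that of [Bh, CN, CFP]. Lemma 1(c) rests on a one-sided version, for the circle, of Viterbo's spectral bound (see [Sh]). Comparing a Lagrangian with its translates is an idea from [GV, V2]. The rectangle arguments in Lemmas 2 and 5 are classical, and the curvature perturbation in §4 is Donnay's [Do].

## 2. An invariant of circles in the cylinder

Throughout the paper, $i_{X_G}\omega=dG$. In this section we work on $\mathbb T\times\mathbb R$ with $\lambda=y\,dx$ and $\omega=d\lambda$, and Hamiltonians have compact support.

An *exact circle* is a smooth embedded essential circle $L$ with $\int_L\lambda=0$. By Moser's argument, a Hamiltonian isotopy carries $L$ to $\{y=0\}$. If $C$ is a smooth essential circle disjoint from $L$, the isotopy can also be chosen to carry $C$ to a horizontal circle.

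A *marked circle* is a pair $\Lambda=(L,u)$, where $L$ is an exact circle and $du=\lambda|_L$. The flow $g_t$ of a Hamiltonian $G_t$ transports markings by
$$u_t(g_tz)=u(z)+\int_0^t\big(\lambda(X_{G_s})+G_s\big)(g_sz)\,ds. \tag{1}$$
This is the action of the contact lift of $g_t$ with contact Hamiltonian $G_t$. It is therefore compatible with the usual composition formula for Hamiltonians.

### Generating functions

We recall the standard theory [Si, V1, Th]. Let $B$ be a closed connected manifold. Let $S:B\times\mathbb R^k\to\mathbb R$ differ from a non-degenerate quadratic form on $\mathbb R^k$ by a function that is bounded together with its first derivatives. Min-max with $\mathbb Z/2$ coefficients, over the point class and the fundamental class of $B$, gives critical values $c_-(S)\le c_+(S)$. When $B$ is a point they coincide, and we write $c(S)$. They have the following properties.

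- **(G1)** $|c_\pm(S)-c_\pm(S')|\le\sup|S-S'|$.
- **(G2)** $c_\pm(-S)=-c_\mp(S)$. The function $S(b,\xi)+S'(b',\xi')$ over $B\times B'$ has min-max values $c_\pm(S)+c_\pm(S')$.
- **(G3)** $c_-(S)\le c(S(b,\cdot))\le c_+(S)$ for every $b\in B$.
- **(G4)** Let $S_t$, $0\le t\le\tau$, be a smooth family with $\partial_tS_t$ bounded. If $\alpha\le\partial_tS_t\le\beta$ at all critical points of $S_t$, then $\alpha\tau\le c_\pm(S_\tau)-c_\pm(S_0)\le\beta\tau$.

Every marked circle $\Lambda=(L,u)$ has such a generating function $S(x,\xi)$ over $\mathbb T$. This means that $(x,\xi)\mapsto(x,\partial_xS)$ identifies the regular level $\{\partial_\xi S=0\}$ with $L$, and that $S$ corresponds to $u$ there. By the Viterbo–Théret theorem, $S$ is unique up to stabilization and fibre-preserving diffeomorphism. These operations do not change min-max values, so
$$m(\Lambda)=c(S(0,\cdot))$$
depends only on $\Lambda$.

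The marked circles $g_t\Lambda$ admit a smooth family of generating functions $S_t$. Differentiating (1) gives
$$\partial_tS_t(x,\xi)=G_t(x,\partial_xS_t)\quad\text{wherever }\partial_\xi S_t=0. \tag{2}$$
Fix $\tau>0$ and define
$$\Delta(G,L)=m(g_\tau\Lambda)-m(\Lambda).$$
This does not depend on the marking.

**Lemma 1.** *Let $L$ and $L'$ be exact circles, and let $t$ range over $[0,\tau]$.*

*(a) If $\alpha\le G_t\le\beta$ on $g_t(L)\cap\{x=0\}$, then $\alpha\tau\le\Delta(G,L)\le\beta\tau$.*

*(b) If $h$ is an autonomous Hamiltonian and $G_t\ge h-\eta$ on $g_t(L)$, then $\Delta(G,L)\ge\Delta(h,L)-\eta\tau$.*

*(c) If a smooth essential circle $C$ is disjoint from $L\cup L'$ and $|\int_C\lambda|\le\delta$, then for every $G$,*
$$|\Delta(G,L)-\Delta(G,L')|\le\delta.$$

*Proof.* (a) Apply (G4) and (2) to $S_t(0,\cdot)$.

(b) Let $\varphi_t$ be the flow of $h$. The path $s\mapsto\varphi_{\tau-s}g_s\Lambda$ joins $\varphi_\tau\Lambda$ to $g_\tau\Lambda$. It is generated by $(G_s-h)\circ\varphi_{s-\tau}$, which is at least $-\eta$ on the moving circle. Apply (a).

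(c) Let $S_t$ and $S'_t$ generate $g_t\Lambda$ and $g_t\Lambda'$, and set
$$\Psi_t(x,\xi,\xi')=S_t(x,\xi)-S'_t(x,\xi').$$
Critical points of $\Psi_t$ correspond to points of $g_tL\cap g_tL'$, and $\partial_t\Psi_t=0$ there by (2). So $c_\pm(\Psi_t)$ do not depend on $t$. By (G2) and (G3), the number $m(g_t\Lambda)-m(g_t\Lambda')$ lies between them. Hence
$$|\Delta(G,L)-\Delta(G,L')|\le\mu:=c_+(\Psi_0)-c_-(\Psi_0).$$

The same argument shows that $\mu$ is unchanged when any Hamiltonian isotopy is applied to both circles. To bound $\mu$, we may therefore assume that $L'=\{y=0\}$ and $C=\{y=b\}$, with $|b|\le\delta$. Then $\mu=c_+(S)-c_-(S)$, where $S$ generates $(L,u)$.

Consider the function
$$P(a,x,\xi,\xi')=S(x+a,\xi)-S(x,\xi')$$
over $\mathbb T^2$. Using $(x+a,x)$ as base coordinates, (G2) gives $c_+(P)=\mu$.

Given a small $\varepsilon>0$, choose a smooth $k:\mathbb T\to\mathbb R$ with $|k|\le\delta/2$ and $k'=-b$ outside $(-\varepsilon,\varepsilon)$. A critical point of $P+k(a)$ gives two points
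$$z_1=(x+a,y),\qquad z_2=(x,y)$$
of $L$ with $y=-k'(a)$. The critical value is $u(z_1)-u(z_2)+k(a)$.

Since $L$ misses $\{y=b\}$, we must have $|a|<\varepsilon$. Since $L$ is compact and embedded, $u(z_1)-u(z_2)$ tends to $0$ uniformly as $\varepsilon\to0$. Thus every critical value of $P+k$ is at most $\delta/2+o(1)$. By (G1),
$$\mu\le c_+(P+k)+\delta/2\le\delta+o(1).$$
Let $\varepsilon\to0$. ∎

## 3. The connecting lemma

Call a hyperbolic periodic point $p$ *full* if each of its four branches contains a transverse homoclinic point of $p$. A *rectangle* of $p$ is a closed disc bounded by two arcs of $W^s(p)$ and two arcs of $W^u(p)$.

**Lemma 2.** *Let $p$ be full and let $w\in W(p)$. There are rectangles of arbitrarily small area containing both $p$ and $w$ in their interior. There are also rectangles of arbitrarily small diameter containing $p$ in their interior.*

*Proof.* Say $w\in W^u(p)$. Each branch contains transverse homoclinic points arbitrarily near to $p$ and arbitrarily far along the branch. Choose an arc $\beta\subset W^u(p)$ that contains $p$ and $w$ in its interior and whose endpoints are transverse homoclinic points. Take short stable arcs through these endpoints.

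Both stable branches are crossed transversally by $W^u(p)$. By the $\lambda$-lemma, arcs of $W^u(p)$ converge in $C^1$, from both sides, to a slight extension of $\beta$. Together with the two stable arcs, they bound rectangles in arbitrarily small neighbourhoods of $\beta$. If $w=p$, then $\beta$ may be taken arbitrarily short. ∎

Let $(M,\omega)$ be a closed connected surface with an area form. A *positive family* consists of area-preserving homeomorphisms $f_t$ of $M$ for $t\in[0,1]$, an open set $\mathcal O\subset[0,1]\times M$, and a smooth function $H:\mathcal O\to[0,\infty)$. We require that $(t,z)\mapsto(t,f_tz)$ be a smooth diffeomorphism of $\mathcal O$, and that on $\mathcal O$
$$f_t^*\omega=\omega,\qquad \partial_tf_t=X_{H_t}\circ f_t.$$
We write $\mathcal O_t$ for the slices of $\mathcal O$. For diffeomorphisms we will take $\mathcal O=[0,1]\times M$; the extra generality is for billiards.

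**Proposition 3.** *Let $f_t$ be a positive family and let $p$ be a full hyperbolic periodic point of $f=f_0$. Let $U$ be a component of $M\setminus K(p)$. Assume that:*

1. *$[0,1]\times\operatorname{orb}(p)\subset\mathcal O\setminus\operatorname{supp}H$;*
2. *there are $q\in U$ and $k\ge1$ with $f_t^k(q)=q$ for all $t$;*
3. *$H_0>0$ on a connected open set $D\subset\mathcal O_0$ that meets both $U$ and $K(p)$.*

*Then for every $\tau\in(0,1]$ there are $t\in[0,\tau]$ and a point $z$ on a homoclinic orbit of $p$ for $f_t$ such that $(t,z)\in\operatorname{supp}H$.*

*Proof.* By assumption 1, all the $f_t$ agree near the orbit of $p$. Write $W^s_t$ and $W^u_t$ for the invariant manifolds of $p$ under $f_t$. They lie in the open invariant set $\mathcal O_t$. Suppose the conclusion fails for some $\tau$. Then
$$(t,f_t^jz)\notin\operatorname{supp}H\quad\text{for all }t\in[0,\tau],\ z\in W^s_t\cap W^u_t,\ j\in\mathbb Z. \tag{3}$$

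An iterate $f_t^n$ is a positive family with Hamiltonian $\sum_{j=0}^{n-1}H_t\circ f_t^{-j}\ge H_t$. Both the assumptions and (3) pass to iterates. We may therefore assume that every $f_t$ fixes $p$ and $q$. Then $f(U)=U$.

**Step 1. Tangles and cores.**

A *tangle* is a set $T=T^s\cup T^u$, where $T^s\subset W^s(p)$ and $T^u\subset W^u(p)$ are compact arcs with $p$ in their interiors. Finite unions of tangles, and their images under $f^{\pm1}$, are tangles. Let $V(T)$ be the component of $M\setminus T$ containing $U$. It decreases as $T$ increases, and $fV(T)=V(fT)$.

Since $T$ is compact and connected, duality gives $H_2(M,M\setminus T)\cong\check H^0(T)=\mathbb Z$. Hence $H_1(V(T))$ is finitely generated. So $V(T)$ is an open surface of finite type, and $\chi(V(T))\le1$.

A *core* of such a surface $V$ is a compact subsurface $\Sigma$ such that $V\setminus\operatorname{int}\Sigma$ is a disjoint union of half-open annuli, one for each end. Every compact subset of $V$ lies in the interior of a smooth core. If one core lies in the interior of another, the region between them consists of one annulus for each end.

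Let $T\subset T'$ be tangles and let $\Sigma'$ be a core of $V(T')$. We claim that no component $Z$ of $V(T)\setminus\operatorname{int}\Sigma'$ is compact. Indeed, $Z$ contains a collar of an end of $V(T')$, so a compact $Z$ would meet $T'$. Its frontier in $M$ would lie in $\partial\Sigma'$, which misses $T'$. Since $T'$ is connected, we would get $p\in T'\subset Z\subset V(T)$, which is false.

Thus each $Z$ has at least one boundary circle and at least one end. So $\chi(Z)\le0$, with equality only for a half-open annulus. It follows that $\chi(V(T))\le\chi(V(T'))$, and that in case of equality $\Sigma'$ is a core of $V(T)$.

The open set $D$ meets $W(p)$. By Lemma 2, choose a rectangle $R$ of area less than that of $U$ whose interior contains $p$ and a point of $D$. Since $U$ is connected and misses $\partial R$, it misses $R$. Choose a tangle $T_0\supset\partial R$ with $\chi(V(T_0))$ maximal, and put $V_0=V(T_0)$. Then
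$$\overline{V_0}\cap\operatorname{int}R=\emptyset, \tag{4}$$
and
$$\text{if }T_0\subset T\subset T',\text{ every core of }V(T')\text{ is a core of }V(T). \tag{5}$$

For a core $\Sigma$ of $V_0$ and an end $e$ of $V_0$, let $\partial_e\Sigma$ be the corresponding boundary circle. Let $a_e(\Sigma)$ be the area of the corresponding component of $V_0\setminus\Sigma$.

**Step 2. There is no flux through the ends.**

Let $\Sigma$ be a core of $V(T_0\cup f^{-1}T_0)$. By (5), both $\Sigma$ and $f\Sigma$ are cores of $V_0$. So $f(\partial_e\Sigma)=\partial_{\sigma(e)}(f\Sigma)$ for a permutation $\sigma$ of the ends. Put
$$\kappa_e=a_{\sigma(e)}(f\Sigma)-a_e(\Sigma).$$
Neither $\sigma$ nor $\kappa_e$ depends on $\Sigma$. Indeed, any two cores lie inside a third, and $f$ maps the annuli between nested cores to the annuli between their images, preserving area.

If $\Sigma$ is a core of $V(\bigcup_{j=0}^nf^{-j}T_0)$, then by (5) these relations apply successively to $\Sigma,f\Sigma,\dots,f^{n-1}\Sigma$. In particular, the permutation associated with $f^n$ is $\sigma^n$. Passing to an iterate of the family, we may assume $\sigma=\mathrm{id}$. For such a core we then have
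$$n\kappa_e=a_e(f^n\Sigma)-a_e(\Sigma).$$
The right side is bounded in absolute value by the area of $M$, and $n$ is arbitrary. So $\kappa_e=0$. We have shown that, for every core $\Sigma$ of $V(T_0\cup f^{-1}T_0)$,
$$f(\partial_e\Sigma)=\partial_e(f\Sigma),\qquad a_e(f\Sigma)=a_e(\Sigma). \tag{6}$$

**Step 3. A test arc and a comparison Hamiltonian.**

The open set $U\cup D\cup\operatorname{int}R$ is connected. Choose a smooth embedded arc $\zeta$ in it from $q$ to $p$. Put $Y=\overline{V_0}\setminus U$. By (4), $\zeta\cap Y$ is a compact subset of $D\setminus\{p,q\}$.

Choose a smooth function $h\ge0$, compactly supported in $D\setminus\{p,q\}$, with $h>0$ on $\zeta\cap Y$ and $h\le H_0/2$ on $D$. Let $\varphi_t$ be its Hamiltonian flow. For small $c_0>0$, the compact set $\zeta\cap\{h\le c_0\}$ misses $Y$. After decreasing $\tau$, we can therefore find a neighbourhood $Y'$ of $Y$ such that, for $0\le t\le\tau$,
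$$h\le H_t\ \text{ on }\mathcal O_t,\qquad h\ge c_0\ \text{ on }\zeta\cap\varphi_t(Y'). \tag{7}$$

The constants $c_0$ and $\tau$ are now fixed. Choose $\delta>0$ with
$$2\delta(1+\tau)<c_0\tau. \tag{8}$$
Since the areas of the $V(T)$ decrease as $T$ increases, there is a tangle $T\supset T_0\cup f^{-1}T_0$ with
$$\operatorname{area}V(T)<\inf_{T''}\operatorname{area}V(T'')+\delta, \tag{9}$$
the infimum being over all tangles.

**Step 4. One Hamiltonian moves the whole tangle.**

Let $\mathcal N$ be a neighbourhood of $p$ on which every $H_t$ is defined and vanishes. Then $f_t^{-1}=f^{-1}$ on $\mathcal N$. Choose local invariant arcs $\ell^u,\ell^s\subset\mathcal N$ about $p$ with $f^{-1}\ell^u\subset\ell^u$ and $f\ell^s\subset\ell^s$. They are local invariant manifolds for every $f_t$.

Choose $N$ with $f^{-N}T^u\subset\ell^u$ and $f^NT^s\subset\ell^s$, and put
$$\hat T=\bigcup_{|j|\le N}f^jT.$$
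Choose $n\ge1$ with $f^{-n}\hat T^u\subset\ell^u$ and $f^n\hat T^s\subset\ell^s$. Define
$$\iota^u_t=f_t^nf^{-n}:\hat T^u\to W^u_t,\qquad \iota^s_t=f_t^{-n}f^n:\hat T^s\to W^s_t.$$
These maps are the inclusions at $t=0$. Their trajectories are integral curves of the Hamiltonians
$$A_t=\sum_{j=0}^{n-1}H_t\circ f_t^{-j}\ \ge H_t,\qquad B_t=-\sum_{j=1}^{n}H_t\circ f_t^{j}\ \le0,$$
respectively. On $\ell^u$ we have $\iota^u_t=\mathrm{id}$ and $A_t=0$. On $\ell^s$ we have $\iota^s_t=\mathrm{id}$ and $B_t=0$.

Let $\mathcal A$ and $\mathcal B$ be the compact traces of $\iota^u_t(\hat T^u)$ and $\iota^s_t(\hat T^s)$ in $[0,\tau]\times M$. By (3), both $A$ and $B$ vanish on an open neighbourhood $\mathcal V$ of $\mathcal A\cap\mathcal B$. Choose disjoint open neighbourhoods, inside $\mathcal O$, of the disjoint compact sets $\mathcal A\setminus\mathcal V$ and $\mathcal B\setminus\mathcal V$. The function equal to $A$ on the first, to $B$ on the second, and to $0$ on $\mathcal V$ is well defined and smooth. Neither trace meets $[0,\tau]\times\{q\}$, since $q$ is a fixed point other than $p$.

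Multiplying by a cutoff, we obtain a smooth function $G$ on $[0,\tau]\times M$ that equals $A$ near $\mathcal A$, equals $B$ near $\mathcal B$, and vanishes near $q$. Its flow $g_t$ agrees with $\iota^u_t$ on $\hat T^u$ and with $\iota^s_t$ on $\hat T^s$. It fixes $p$ and $q$.

On $g_t(f^NT^u)$ we have $G_t\ge H_t\ge h$. On $g_t(f^NT^s)=f^NT^s\subset\ell^s$ we have $G_t=h=0$. Likewise, $G_t\le0$ on $g_t(f^{-N}T^s)$ and $G_t=0$ on $g_t(f^{-N}T^u)$. By compactness, $T$ has an open neighbourhood $\mathcal W\subset\mathcal O_0$ such that, for $0\le t\le\tau$,
$$G_t\ge h-\delta\ \text{ on }g_t(f^N\mathcal W),\qquad G_t\le\delta\ \text{ on }g_t(f^{-N}\mathcal W). \tag{10}$$

**Step 5. Three circles.**

By (9), choose a smooth core $\hat\Sigma$ of $V(\hat T)$ with $q$ in its interior and
$$\operatorname{area}\big(V(T)\setminus\hat\Sigma\big)<\delta.$$
The arc $\zeta$ starts inside $\hat\Sigma$ and ends outside it. So some boundary circle $C=\partial_e\hat\Sigma$ has odd intersection number with $\zeta$.

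For $|j|\le N$ we have $f^j\hat T\supset T$, so $f^j\hat\Sigma$ is a core of $V(T)$ by (5). By (6),
$$\partial_e(f^j\hat\Sigma)=f^jC,\qquad a_e(f^j\hat\Sigma)=a_e(\hat\Sigma).$$

The frontier of $V(T)$ lies in $T\cap Y$. We can therefore choose a smooth core $\Sigma$ of $V(T)$ that contains all these $f^j\hat\Sigma$ in its interior and satisfies $\partial\Sigma\subset\mathcal W\cap Y'$. Put $L=\partial_e\Sigma$.

The annulus between $f^{-j}C$ and $L$ has area
$$\delta'=a_e(\hat\Sigma)-a_e(\Sigma),$$
independently of $j$. The case $j=0$ shows that $\delta'<\delta$. Let $E_j$ be the image of this annulus under $f^j$. It has area $\delta'$ and smooth boundary $C\cup f^jL$. It misses $p$ and $\operatorname{int}\hat\Sigma$. In particular, all the $E_j$ miss $q$ and are attached to the same side of $C$.

**Step 6. The contradiction.**

In $M^\circ=M\setminus\{p,q\}$, the interior of $\zeta$ is a properly embedded line having odd intersection number with $C$. So $C$ is non-contractible in $M^\circ$. Let $\Omega\to M^\circ$ be the cover associated with the infinite cyclic group generated by $C$. It is an open annulus, and $C$ lifts to an essential circle $\tilde C$. Some lift $\tilde\zeta$ of the line has odd intersection number with $\tilde C$, and so joins the two ends of $\Omega$.

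Choose coordinates $(x,s)\in\mathbb T\times\mathbb R$ on $\Omega$ in which $\tilde\zeta=\{x=0\}$ and the lifted area form is $\rho\,ds\wedge dx$ with $\rho>0$. Put $y=\int_0^s\rho(x,s')\,ds'$. Then $(x,y)$ embeds $\Omega$ symplectically in the cylinder of §2, and $\Omega\cap\{x=0\}=\tilde\zeta$.

Lift $E_0$, $E_N$ and $E_{-N}$ to annuli attached to $\tilde C$. Their other boundary circles $L_0$, $L_+$ and $L_-$ are lifts of $L$, $f^NL$ and $f^{-N}L$. They are disjoint from $\tilde C$ and lie on the same side of it, and each bounds area $\delta'$ with it. After a translation in $y$, all three are exact and $|\int_{\tilde C}\lambda|=\delta'<\delta$.

The flows $g_t$ and $\varphi_t$ fix $p$ and $q$, so they lift to $\Omega$. Lift $G$ and $h$, and cut them off outside a compact neighbourhood of the traces of the three circles under both flows for $0\le t\le\tau$. Lemma 1 now gives
$$
\begin{aligned}
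c_0\tau&\le\Delta(h,L_0) &&\text{by (a) and (7)}\\
&\le\Delta(h,L_+)+\delta &&\text{by (c)}\\
&\le\Delta(G,L_+)+\delta+\delta\tau &&\text{by (b) and (10)}\\
&\le\Delta(G,L_-)+2\delta+\delta\tau &&\text{by (c)}\\
&\le2\delta+2\delta\tau &&\text{by (a) and (10).}
\end{aligned}
$$
This contradicts (8). ∎

To pass from perturbations to residual sets, we use the usual Baire argument.

**Lemma 4.** *Let $\mathcal X$ be $\Upsilon^r$ or $\mathrm{Diff}^r_\omega(M)$. Consider two conditions $\mathsf A$ and $\mathsf B$ on triples $(f,p,I)$, where $f\in\mathcal X$, $p$ is a hyperbolic periodic point, and $I$ belongs to a fixed countable family. Suppose that both conditions persist under small perturbations, with $p$ replaced by its continuation. Suppose also that whenever $\mathsf A$ holds, an arbitrarily small perturbation achieves $\mathsf B$. Then, for $f$ in a residual set, $\mathsf A$ implies $\mathsf B$ for all $p$ and $I$.*

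*Proof.* Since $\mathcal X$ is second countable, countably many local continuations $f\mapsto p_i(f)$, defined on open sets, account for all hyperbolic periodic points. For each $i$ and $I$, the set where $\mathsf A$ holds and $\mathsf B$ fails is nowhere dense. Remove these sets. ∎

## 4. Proof of Theorem A

We use two known facts.

**(B1)** For every $n$, there is a dense set of $C^\infty$ tables in $\Upsilon^r$ for which all hyperbolic points of period $n$ are full.

This is [Z, Propositions 5.3 and 5.6] on convex spheres and [XZ, Corollary 4.4] in the plane, in the numbering of the arXiv versions. It is the only place where the hypothesis on the ambient curvature is used.

**(B2)** For a $C^\infty$ table, essential invariant circles accumulate on both boundary circles of the phase space.

This is Lazutkin's theorem [La]. We recall why it holds for any ambient metric. In arclength and angle, the billiard map extends smoothly to $\theta=0$, with
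$$s'=s+a(s)\theta+O(\theta^2),\qquad \theta'=\theta+b(s)\theta^2+O(\theta^3).$$
Here $a=2/\kappa>0$, where $\kappa$ is the geodesic curvature. Invariance of $\sin\theta\,ds\wedge d\theta$ gives $a'+3b=0$. In the coordinates $X=\int a^{-2/3}ds$ and $Y=a^{1/3}\theta$, the map becomes
$$(X,Y)\mapsto\big(X+Y+O(Y^2),\ Y+O(Y^3)\big),$$
and Moser's small twist theorem [Mo] applies. Time reversal gives the same result at $\theta=\pi$.

Apply Lemma 4 to a countable base of open arcs $I\subset\mathbb T$, with the conditions:

- $\mathsf A$: the arc $I$ meets $\pi(W(p))$;
- $\mathsf B$: a transverse homoclinic orbit of $p$ has a reflection in $I$.

Both conditions are open. Suppose $\mathsf A$ holds. By (B1), we may assume that $\gamma$ is $C^\infty$ and that $p$ is full. We achieve $\mathsf B$ by two $C^\infty$-small perturbations.

### Creating a homoclinic orbit through $I$

The set $\pi(W(p))$ is connected. It is not a point, since the stable and unstable directions at $p$ are not both vertical. So there is an open arc $J$ that meets $\pi(W(p))$ and satisfies $\bar J\subset I\setminus\pi(\operatorname{orb}(p))$.

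Let $w\ge0$ be a smooth function that is positive exactly on $J$, and let $\nu$ be the outer unit normal. For small $t\ge0$, the curves $x\mapsto\exp_{\gamma(x)}(tw(x)\nu(x))$ are tables. Reparametrize them by a flow supported in $\bar J$ to remove the tangential velocity, and rescale $t$. This gives a smooth family of tables $\gamma_t$, $t\in[0,1]$, with $\gamma_0=\gamma$ and
$$\partial_t\gamma_t=v_t\nu_t,$$
where $v_t>0$ on $J$ and $v_t=0$ elsewhere.

Use the coordinates $x$ and $y=|\gamma_t'(x)|\cos\theta$. The phase space of $\gamma_t$ is
$$\mathcal O_t=\{|y|<|\gamma_t'(x)|\}\subset\mathbb T\times\mathbb R.$$
Let $l_t(x,x')$ be the distance from $\gamma_t(x)$ to $\gamma_t(x')$. The billiard map $f_t(x,y)=(x',y')$ is given by
$$y=-\partial_1l_t,\qquad y'=\partial_2l_t.$$
Thus $f_t^*\lambda-\lambda=dl_t$. Differentiating in $t$ gives $\partial_tf_t=X_{H_t}\circ f_t$, where, by the first variation of length,
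$$H_t(x',y')=(\partial_tl_t)(x,x')=v_t(x)\sin\theta+v_t(x')\sin\theta'\ \ge0. \tag{11}$$

Take a compact annulus containing all the $\overline{\mathcal O_t}$ in its interior, and cap it with two discs to obtain a sphere $M$ with an area form. Each $f_t$ extends continuously to $\partial\mathcal O_t$ as the identity. Extend it by the identity to the rest of $M$. The result is a positive family.

We check the assumptions of Proposition 3. Assumption 1 holds because the orbit of $p$ has no reflection in $\bar J$. Let $q$ be a point of the lower cap, and let $U$ be the component of $M\setminus K(p)$ containing it. Every $f_t$ fixes $q$, so assumption 2 holds.

The connected set $W(p)$ cannot meet an invariant circle that misses $p$. By (B2), $K(p)$ is therefore a compact subset of $\mathcal O_0$, and $U$ contains a collar of the lower boundary of $\mathcal O_0$. The strip
$$D=\{(x,y)\in\mathcal O_0:x\in J\}$$
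is connected and meets both $U$ and $K(p)$. By (11), $H_0>0$ on $D$. This is assumption 3.

Proposition 3 gives arbitrarily small $t$ for which a homoclinic orbit of $p$ meets $\operatorname{supp}H$. By (11), this orbit has a reflection in $\bar J\subset I$.

### Making the orbit transverse

Rename the new table $\gamma$ and its billiard map $f$, and let $(z_k)_{k\in\mathbb Z}$ be the homoclinic orbit. Suppose it is not transverse. Let $\xi_k=Df^k\xi_0\ne0$ be tangent to both invariant manifolds at $z_k$.

Since there are no conjugate points, $Df$ never maps a non-zero vertical vector to a vertical vector. So the local stable manifold of some point of $\operatorname{orb}(p)$ is a smooth graph over $x$. It contains infinitely many $z_k$. Hence there is $k_0$ with
$$dx(\xi_{k_0})\ne0,\qquad x_*:=\pi(z_{k_0})\notin\pi(\operatorname{orb}(p)).$$
As $|k|\to\infty$, the points $\pi(z_k)$ accumulate only on $\pi(\operatorname{orb}(p))$. So $x_*$ is visited finitely often and is isolated among the reflection points.

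Displace $\gamma$ along its outer normal by $\varepsilon w_*(x)$. Here $w_*=(x-x_*)^2/2$ near $x_*$, and $\operatorname{supp}w_*$ contains no other reflection point of either orbit. Both orbits persist. For large $n$, the unstable direction at $z_{-n}$ and the stable direction at $z_n$ are unchanged.

For a chord of the orbit with an endpoint at $x_*$, the second derivative of its length with respect to that endpoint increases by $\varepsilon\sin\theta$. The other second derivatives are unchanged. Each visit to $x_*$ therefore inserts the shear
$$\xi\mapsto\xi+2\varepsilon\sin\theta_k\,dx(\xi)\,\partial_y$$
into the derivative along the orbit. Consequently,
$$\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\omega\big(Df_\varepsilon^{2n}\xi_{-n},\,\xi_n\big)=\sum_{k:\ \pi(z_k)=x_*}2\sin\theta_k\,dx(\xi_k)^2>0.$$
So the orbit is transverse for small $\varepsilon\ne0$. This achieves $\mathsf B$ and proves Theorem A. ∎

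## 5. Proof of Theorem B

There is a residual set $\mathcal G\subset\mathrm{Diff}^\infty_\omega(M)$ on which the following hold.

- **(D1)** Every periodic point is hyperbolic or elliptic, and all intersections of stable and unstable manifolds are transverse [Ro].
- **(D2)** Every elliptic periodic point has arbitrarily small closed neighbourhoods invariant under an iterate of $f$ [Mo, Ro].
- **(D3)** The four branches of each hyperbolic periodic point have the same closure [Ma]; see also [OC].
- **(D4)** Every hyperbolic periodic point has a transverse homoclinic point [LS, Theorem 1].
- **(D5)** Periodic points are dense [CPZ, Corollary 1.2]; see also [AI, EH].

**Lemma 5.** *Let $f\in\mathcal G$ and let $p$ be a hyperbolic periodic point.*

*(a) The point $p$ is full.*

*(b) Every periodic point $p'\in K(p)$ is hyperbolic and satisfies $p'\in\mathcal H(p')=\mathcal H(p)$.*

*Proof.* (a) By (D4), some branches $\beta^u$ and $\beta^s$ cross transversally. The $\lambda$-lemma gives a small rectangle in the quadrant between them, with a corner at $p$ and sides in $\beta^u\cup\beta^s\cup\{p\}$, whose interior meets $\beta^u$. The other two branches start outside this rectangle, and by (D3) they enter it. So the other unstable branch meets $\beta^s$, and the other stable branch meets $\beta^u$. These intersections are transverse by (D1).

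(b) We may assume $p'\ne p$. A closed set that is invariant under an iterate of $f$ and misses $p$ also misses $W(p)$. So (D2) shows that $p'$ is not elliptic.

By (a) and Lemma 2, there is a rectangle of $p'$ that contains $p'$ in its interior and misses $p$. By (D3), both $W^u(p)$ and $W^s(p)$ enter it. Thus $W^u(p)$ meets $W^s(p')$ and $W^s(p)$ meets $W^u(p')$, transversally by (D1). By the $\lambda$-lemma for a common iterate, each invariant manifold of either point accumulates in $C^1$ on compact arcs of the corresponding manifold of the other. Hence $\mathcal H(p)=\mathcal H(p')$. This set contains $p'$ by (D4). ∎

### The case $r=\infty$

Apply Lemma 4 to a countable base of open discs $I\subset M$, with the conditions:

- $\mathsf A$: the disc $I$ meets $W(p)$;
- $\mathsf B$: a transverse homoclinic orbit of $p$ meets $I$.

Suppose $\mathsf A$ holds. We may assume $f\in\mathcal G$. If $I\subset K(p)$, then $I$ contains a periodic point by (D5). That point lies in $\mathcal H(p)$ by Lemma 5(b), so $\mathsf B$ already holds.

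Otherwise $I$ meets a component $U$ of $M\setminus K(p)$. By (D5), $U$ contains a periodic point $q$. Join a point of $U$ to a point of $W(p)$ by a path in $I$ that avoids the orbits of $p$ and $q$. Choose a smooth $H\ge0$ that is positive on a connected neighbourhood $D$ of this path and whose support lies in $I$ and avoids those two orbits. Let $\phi^t_H$ be its Hamiltonian flow.

By Lemma 5(a), Proposition 3 applies to $f_t=\phi^t_H\circ f$. For arbitrarily small $t$, it gives a point $z\in I$ on a homoclinic orbit of $p$. The point $z$ is isolated in the closure of its orbit. If the orbit is not transverse, composing with a small area-preserving rotation, centred at $z$ and supported near $z$, makes it transverse. This achieves $\mathsf B$.

Lemma 4 now gives a residual set $\mathcal G'\subset\mathcal G$ on which, for every $p$,
$$W(p)\subset\bigcup_j\mathcal H(f^jp),$$
the union being finite. Let $x\in W(p)$, and choose $j$ with $x\in\mathcal H(f^jp)$. This set is closed and invariant under an iterate of $f$ that fixes $p$, so it contains $p$. Thus $p\in K(f^jp)$, and Lemma 5(b) gives $\mathcal H(f^jp)=\mathcal H(p)$.

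Therefore $K(p)=\mathcal H(p)$. Since $\mathcal H(p)\subset\overline{W^s(p)}\cap\overline{W^u(p)}$, the theorem follows for $r=\infty$.

### The case $r<\infty$

Apply Lemma 4 with the same $\mathsf A$, and let $\mathsf B$ now say that $I$ contains a transverse homoclinic point of $p$ itself. Smooth area-preserving diffeomorphisms are $C^r$-dense [Ze], so $\mathcal G'$ is $C^r$-dense. On $\mathcal G'$, condition $\mathsf A$ implies $\mathsf B$. Hence the hypothesis of Lemma 4 holds, and $K(p)=\mathcal H(p)$ for all $p$ on a $C^r$-residual set. ∎
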